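# Talagrand's isoperimetric inequality for matroids and strongly log-concave measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be the uniform measure on the bases of a matroid or, more generally, a homogeneous strongly log-concave measure. For a set $A$ of bases and $S\in A$, let $s_A(S)$ count the elements of $S$ that can be exchanged so as to leave $A$. We prove that
$$
\mathbb E\sqrt{s_A}\ \ge\ \mu(A)\bigl(1-\mu(A)\bigr).
$$
Both the exponent $1/2$ and the constant $1$ are best possible. This extends Talagrand's isoperimetric inequality from the discrete cube to all matroids, and strengthens the expansion theorem of Anari, Liu, Oveis Gharan and Vinzant, which has $s_A$ in place of $\sqrt{s_A}$. We also obtain the robust form of the inequality, a dimension-free $L^1$ Poincaré inequality, and a logarithmic improvement for small sets. The results extend to high-dimensional expanders and to Gibbs samplers. The proof uses an integrated Bochner inequality and a cut-off, and needs no pointwise curvature bound.

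## 1. Introduction

Our aim is to prove an isoperimetric inequality for the bases of a matroid that is as strong as Talagrand's inequality for independent bits.

We begin with the notions involved. Throughout, $\mu$ is a probability measure on the $r$-element subsets of a finite set $U$, and $\mathcal B$ is its support. We write $S-i+j$ for $(S\setminus\{i\})\cup\{j\}$.

**Definition.** The *exchange graph* has vertex set $\mathcal B$, with $S$ and $S'$ adjacent if $|S\cap S'|=r-1$. For $A\subset\mathcal B$ and $S\in A$, the *sensitivity* of $A$ at $S$ is
$$
s_A(S)=\#\{i\in S:\ S-i+j\in\mathcal B\setminus A\ \text{ for some } j\}.
$$
For $S\notin A$ we put $s_A(S)=0$.

**Definition.** The measure $\mu$ is *strongly log-concave* if the polynomial $\sum_S\mu(S)\prod_{i\in S}z_i$ and all its non-zero partial derivatives, of every order, are log-concave on the positive orthant.

This class contains the uniform measure on the bases of any matroid, and all homogeneous strongly Rayleigh measures [1], [5]. Weighted spanning trees and determinantal projection measures are examples.

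**Definition.** The measure $\mu$ satisfies *Talagrand's inequality* with constant $c$ if
$$
\mathbb E\sqrt{s_A}\ \ge\ c\,\mu(A)\bigl(1-\mu(A)\bigr)\qquad\text{for all } A\subset\mathcal B. \tag{1.1}
$$

The cube $\{0,1\}^r$ is the set of bases of the matroid in which one element is picked from each of $r$ pairs. For the cube, Talagrand [20] proved (1.1) with an absolute constant, and with an additional logarithmic factor for small sets. His inequality contains the edge and vertex isoperimetric inequalities up to constants, and also the inequality of Margulis [16], which relates the two boundaries. Other proofs and refinements are in [3], [9], [10]. A robust form, in which each boundary edge may be charged to either of its endpoints, was introduced by Khot, Minzer and Safra [13] for monotonicity testing.

For matroids, Mihail and Vazirani conjectured that the exchange graph has edge expansion at least $1$. Feder and Mihail [12] proved this for balanced matroids, and Anari, Liu, Oveis Gharan and Vinzant [1] proved it in general. The spectral gap bound of [1] gives
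$$
\mathbb E\, s_A\ \ge\ \mu(A)\bigl(1-\mu(A)\bigr) \tag{1.2}
$$
for every strongly log-concave $\mu$. Entropy inequalities for this class were found by Cryan, Guo and Mousa [6]; see also Ercan [11]. Inequality (1.2) is much weaker than (1.1). It allows a set of measure $1/2$ whose boundary has measure of order $1/r$, with every boundary point having sensitivity of order $r$.

The known proofs of (1.1) use independence of the coordinates, or a pointwise bound on the gradient of the semigroup, as in Ledoux's proof of Buser's inequality [15] and its discrete version [14]. No such bound is known for general matroids. To our knowledge, (1.1) with an absolute constant was open even for spanning trees.

We prove it for every strongly log-concave measure, with $c=1$. The relation of our method to earlier ones is discussed at the end of Section 2.

## 2. Statement of the results

**Notation.**

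- $\mathbb E$, $\operatorname{Var}$, $\langle\cdot,\cdot\rangle$, $\|\cdot\|$: expectation, variance, and the scalar product and norm of $L^2(\mu)$;
- $\operatorname{osc}f=\max f-\min f$;
- $T^+=\{S\in\mathcal B: S\supset T\}$, for $|T|=r-1$;
- $Lf(S)=\sum_{i\in S}\bigl(f(S)-\mathbb E[f\mid (S-i)^+]\bigr)$. Thus $-L$ generates the bases-exchange walk in which each element of $S$ is resampled at rate $1$;
- $w_R(u,v)=\mu(R\cup\{u,v\})$, for $|R|=r-2$ and $u,v\notin R$, with $w_R(u,u)=0$;
- $P_R(u,v)=w_R(u,v)/\sum_{v'}w_R(u,v')$, on the set of those $u$ for which the denominator is positive.

The following quantity treats the one-sided, two-sided and robust versions of (1.1) together.

**Definition.** The *perimeter* of a function $f:\mathcal B\to\mathbb R$ is
$$
\operatorname{Per}f=\inf_c\ \mathbb E\Bigl(\sum_{i\in S}\bigl(f(S)-c(S-i)\bigr)^2\Bigr)^{1/2},
$$
where $c$ ranges over all real functions on the $(r-1)$-element sets.

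We make two assumptions on $\mu$.

**Assumption 1.** The exchange graph is connected.

**Assumption 2.** There is a $\delta\in(0,1]$ such that, for every $R$ with $w_R\neq0$, the second largest eigenvalue of $P_R$ is at most $(1-\delta)/r$.

These are the hypotheses of Oppenheim's theory of high-dimensional expanders [19].

*Every strongly log-concave measure satisfies Assumptions 1 and 2 with $\delta=1$.* Indeed, its support is the set of bases of a matroid, and each non-zero $w_R$ has exactly one positive eigenvalue [1], [5]. By Sylvester's law of inertia, the same is then true of $P_R$.

For the uniform measure on bases this can be seen directly. After deleting zero rows and columns, $w_R$ is proportional to $\mathbf 1\mathbf 1^{\mathsf T}-\sum_C\mathbf 1_C\mathbf 1_C^{\mathsf T}$, where $C$ runs over the parallel classes of the contraction by $R$.

**Theorem 1.** *Under Assumptions 1 and 2, every $f:\mathcal B\to\mathbb R$ satisfies*
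$$
\operatorname{Var}f\ \le\ \frac1\delta\cdot\operatorname{osc}f\cdot\operatorname{Per}f. \tag{2.1}
$$

Call an edge of the exchange graph a *boundary edge* of $A$ if exactly one of its endpoints lies in $A$. Let $\chi$ assign each boundary edge to one of its endpoints. Let $s_\chi(S)$ be the number of $i\in S$ such that some edge $\{S,S-i+j\}$ is assigned to $S$.

**Corollary to Theorem 1.** *Under Assumptions 1 and 2, for every $A$ and every $\chi$,*
$$
\mathbb E\sqrt{s_\chi}\ \ge\ \operatorname{Per}\mathbf 1_A\ \ge\ \delta\,\mu(A)\bigl(1-\mu(A)\bigr). \tag{2.2}
$$
*In particular, every strongly log-concave measure satisfies Talagrand's inequality with constant $1$.*

The second inequality in (2.2) is (2.1) for $f=\mathbf 1_A$. For the first, we choose $c(T)$ as follows.

- If $\mathbf 1_A$ is constant on $T^+$, then $c(T)$ is this constant.
- Otherwise, if every member of $T^+\cap A$ is assigned an edge inside $T^+$, then $c(T)=0$.
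- In the remaining case some $S\in T^+\cap A$ is assigned no such edge. Then every member of $T^+\setminus A$ is assigned its edge to $S$, and we put $c(T)=1$.

With this choice, $\mathbf 1_A(S)\ne c(S-i)$ only if $i$ is counted in $s_\chi(S)$, which proves (2.2). Assigning each boundary edge to its endpoint in $A$ gives $s_\chi=s_A$.

Next we remove the dependence on the oscillation.

**Theorem 2.** *Under Assumptions 1 and 2, if $m$ is a median of $f$, then*
$$
\mathbb E|f-m|\ \le\ \frac{46}{\delta}\operatorname{Per}f.
$$

The perimeter also controls the high frequencies of $f$, and this gives Talagrand's logarithmic factor. Let $b$ be the minimum of $\mu(S)/\mu\bigl((S-i)^+\bigr)$ over $S\in\mathcal B$ and $i\in S$. For the uniform measure on bases, $b\ge1/|U|$.

**Theorem 3.** *(a) Under Assumptions 1 and 2, for every $f$ and every $\lambda>0$,*
$$
\bigl\langle f,\,L(\lambda+L)^{-1}f\bigr\rangle\ \le\ \frac{\operatorname{osc}f\cdot\operatorname{Per}f}{2\sqrt{\delta\lambda}}.
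$$
*(b) If $\mu$ is strongly log-concave and $0<\mu(A)<1/4$, then*
$$
\operatorname{Per}\mathbf 1_A\ \ge\ \frac{\mu(A)}2\sqrt{\frac{\log\bigl(1/(4\mu(A))\bigr)}{2+\log(1/b)}}.
$$

On the cube $b=1/2$, so Theorems 1 and 3 recover the full form of Talagrand's theorem for the uniform measure. Part (a) for the cube is, up to constants, the Fourier tail bound of [10].

The same argument applies to dependent random variables. Let $X=(X_1,\dots,X_r)$ take finitely many values. Let $E_a$ denote conditional expectation given all coordinates except $X_a$, and put
$$
D_a=I-E_a,\qquad L=\sum_aD_a,\qquad \mathcal E(f)=\langle f,Lf\rangle=\sum_a\|D_af\|^2. \tag{2.3}
$$
In this setting
$$
\operatorname{Per}f=\inf\ \mathbb E\Bigl(\sum_a(f-c_a)^2\Bigr)^{1/2},
$$
where the infimum is over functions $c_a$ with $E_ac_a=c_a$.

For $a\ne a'$, let $\theta_{aa'}$ be the largest value, over all conditionings on the other coordinates, of the maximal correlation of $X_a$ and $X_{a'}$. Let $\theta$ be the operator norm of the matrix $(\theta_{aa'})$ with zero diagonal.

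**Theorem 4.** *Suppose that $\gamma\operatorname{Var}f\le\mathcal E(f)$ for all $f$, where $\gamma>0$. Put $K^2=1+(\theta+\theta^2)/\gamma$. Then, for every $f$ with median $m$,*
$$
\operatorname{Var}f\le\frac{1+K}{2\sqrt\gamma}\operatorname{osc}f\cdot\operatorname{Per}f,
\qquad
\mathbb E|f-m|\le\frac{23(1+K)}{\sqrt\gamma}\operatorname{Per}f. \tag{2.4}
$$
*If $\theta<1$ and the Gibbs sampler is irreducible, one may take $\gamma=1-\theta$.*

For a spin system with pair interactions on a graph of maximum degree $\Delta$, we have $\theta\le\Delta$. So in bounded degree a spectral gap alone implies Talagrand's inequality. Hard constraints are allowed, and no lower bound on the conditional probabilities is needed.

We now compare the method with earlier ones.

Expanding $\|Lh\|^2$ into two-site terms is the discrete Bochner method of Boudou, Caputo, Dai Pra and Posta [4], and is close to Oppenheim's argument [19]. The quantity $2\|Lh\|^2$ is the rate at which the sum of conditional variances $\mathcal E(h)$ decreases along the dynamics. In Theorem 4 we bound its off-diagonal terms by the norm of an interaction matrix, as Marton [17] does for a sum of conditional entropies.

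To obtain a spectral gap, one discards the non-negative second-order part of this expansion. We keep it, and use it to bound the Dirichlet energy of the length of the gradient. This combination of the Bochner and Kato inequalities is classical in geometry, and appears in matrix form in Milman's account of the KLS theorem [18]. Our additional step is a cut-off, which lets this energy bound replace a pointwise gradient bound.

**Remark.** The results are sharp in three respects.

1. For $r=1$ and $A$ a single element of probability $p$, we have $\mathbb E\sqrt{s_A}=p$. Letting $p\to0$ shows that the constant $1$ cannot be increased.
2. For the majority set in the cube, with $r$ odd, $s_A$ equals $(r+1)/2$ on a set of measure $O(r^{-1/2})$ and vanishes elsewhere. Hence $\mathbb E\,s_A^\alpha\to0$ for every $\alpha<1/2$.
3. For a single point $A$ of $\{1,\dots,q\}^r$, we have $\mathbb E\sqrt{s_A}=\mu(A)\sqrt r$, $\log(1/\mu(A))=r\log q$ and $b=1/q$. So the factor $\log(1/b)$ in Theorem 3(b) is necessary.

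We have not tried to optimize the constant in Theorem 2.

**Example.** Let $A$ contain half of the spanning trees of a connected graph with $r+1$ vertices. Let $V$ be a set of trees that meets every boundary edge of $A$. Assigning each boundary edge to an endpoint in $V$ gives $s_\chi\le r\mathbf 1_V$. Hence $\mu(V)\ge1/(4\sqrt r)$ by (2.2), whereas (1.2) gives only the order $1/r$ for the vertex boundary.

The Cauchy–Schwarz inequality also gives the Margulis-type bound $\mu(s_A>0)\cdot\mathbb E\,s_A\ge1/16$.

## 3. Proof of Theorems 1–4

We first put all four theorems in the setting (2.3). Given $\mu$, let $X=(X_1,\dots,X_r)$ list the elements of a $\mu$-random set in uniformly random order. Functions on $\mathcal B$ are then the symmetric functions of $X$, and on them the two definitions of $L$ agree. A function $c$ on $(r-1)$-element sets gives functions $c_a=c(\{X_{a'}:a'\ne a\})$ with $E_ac_a=c_a$.

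Let $\mathcal F$ be the space of symmetric functions in the case of Theorems 1–3, and the space of all functions in the case of Theorem 4. In both cases $L$ maps $\mathcal F$ into itself. We use only two properties, required for all $h\in\mathcal F$:
$$
\gamma\operatorname{Var}h\le\mathcal E(h), \tag{3.1}
$$
$$
\sum_a\mathcal E(D_ah)=\sum_{a,a'}\|D_{a'}D_ah\|^2\le K^2\|Lh\|^2. \tag{3.2}
$$
The functions $D_ah$ need not belong to $\mathcal F$.

**Auxiliary Theorem.** *(i) Under Assumptions 1 and 2, (3.1) and (3.2) hold with $\gamma=\delta$ and $K^2=1/\delta$.*

*(ii) In the setting of Theorem 4, (3.2) holds with $K^2=1+(\theta+\theta^2)/\gamma$. If $\theta<1$ and the Gibbs sampler is irreducible, then (3.1) holds with $\gamma=1-\theta$.*

We prove this in Section 4. In case (i) we have $(1+K)/(2\sqrt\gamma)\le1/\delta$. So Theorems 1, 2 and 4 follow once (2.4) is derived from (3.1) and (3.2).

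**Notation.** We write $|Dh|=\bigl(\sum_a(D_ah)^2\bigr)^{1/2}$, so that $\bigl\||Dh|\bigr\|^2=\mathcal E(h)$. For $f\in\mathcal F$ and functions $c_a$ with $E_ac_a=c_a$, we put
$$
\Pi=\mathbb E\Bigl(\sum_a(f-c_a)^2\Bigr)^{1/2}.
$$
It suffices to prove each inequality with $\Pi$ in place of $\operatorname{Per}f$.

The proof rests on two propositions.

**Proposition 1.** *If $u=(u_1,\dots,u_n)$ is a vector of functions and $\Psi:\mathbb R^n\to\mathbb R$ is $1$-Lipschitz, then $\mathcal E(\Psi(u))\le\sum_j\mathcal E(u_j)$. In particular, for $h_1,\dots,h_n\in\mathcal F$ and $G=\bigl(\sum_j|Dh_j|^2\bigr)^{1/2}$,*
$$
\mathcal E(G)\le K^2\sum_j\|Lh_j\|^2. \tag{3.3}
$$

*Proof.* Let $X^{(a)}$ be obtained from $X$ by resampling the coordinate $a$ from its conditional law. For any function $v$,
$$
\|D_av\|^2=\tfrac12\,\mathbb E\bigl(v(X)-v(X^{(a)})\bigr)^2.
$$
The first claim follows from this formula. For the second, let $\Psi$ be the Euclidean norm, let $u$ consist of all the functions $D_ah_j$, and apply (3.2). ∎

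**Proposition 2.** *Suppose that $f$ and all the $c_a$ take values in an interval of length $\omega$. Let $h$ be any function, let $G\ge0$ and $M>0$, and put $\varphi=(1-G/M)_+$. Then*
$$
\langle f,Lh\rangle\le\sum_a\mathbb E\bigl[(f-c_a)\,\varphi\,D_ah\bigr]
+\frac{\omega}{2M}\Bigl(\|G\|\,\|Lh\|+\sqrt{\mathcal E(G)\,\mathcal E(h)}\Bigr). \tag{3.4}
$$

*Proof.* Since $\mathbb E\,Lh=0$, we may subtract a common constant from $f$ and the $c_a$. So assume that they are all bounded by $\omega/2$ in absolute value.

Put $\psi=1-\varphi=\min(1,G/M)$. Then $\|\psi\|\le\|G\|/M$, and $\mathcal E(\psi)\le\mathcal E(G)/M^2$ by Proposition 1.

The function $D_ah$ is orthogonal to every function fixed by $E_a$. Therefore
$$
\langle f,Lh\rangle=\sum_a\mathbb E\bigl[(f-c_a)D_ah\bigr]
=\sum_a\mathbb E\bigl[(f-c_a)\varphi D_ah\bigr]+\mathbb E[f\psi\,Lh]-\sum_a\mathbb E[c_a\psi\,D_ah]. \tag{3.5}
$$
The middle term on the right is at most $\frac{\omega}{2M}\|G\|\,\|Lh\|$.

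In the last term, $c_aE_a\psi$ is fixed by $E_a$, so $\psi$ may be replaced by $D_a\psi$. By the Cauchy–Schwarz inequality,
$$
\Bigl|\sum_a\mathbb E[c_a\psi\,D_ah]\Bigr|
=\Bigl|\sum_a\mathbb E[c_a\,D_a\psi\,D_ah]\Bigr|
\le\frac\omega2\sqrt{\mathcal E(\psi)\,\mathcal E(h)}
\le\frac{\omega}{2M}\sqrt{\mathcal E(G)\,\mathcal E(h)}.
$$
Inserting these two bounds into (3.5) gives (3.4). ∎

**Proof of Theorem 1 and of the first inequality in (2.4).** Moving each $c_a$ to the nearest point of $[\min f,\max f]$ preserves $E_ac_a=c_a$ and does not increase $\Pi$. So we may take $\omega=\operatorname{osc}f$.

Let $h\in\mathcal F$, and apply Proposition 2 with $G=|Dh|$. Since $\varphi G\le M/4$ everywhere, the first term in (3.4) is at most $M\Pi/4$. Using (3.3) in the second term, we get
$$
\langle f,Lh\rangle\le\frac{M\Pi}4+\frac{\omega(1+K)}{2M}\sqrt{\mathcal E(h)}\,\|Lh\|.
$$
Taking the infimum over $M>0$,
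$$
\langle f,Lh\rangle\le\Bigl(\frac{1+K}2\,\omega\,\Pi\,\sqrt{\mathcal E(h)}\,\|Lh\|\Bigr)^{1/2}. \tag{3.6}
$$

By (3.1), there is an $h\in\mathcal F$ with $Lh=f-\mathbb Ef$. It satisfies
$$
\langle f,Lh\rangle=\|Lh\|^2=\operatorname{Var}f,\qquad \mathcal E(h)\le\gamma^{-1}\operatorname{Var}f.
$$
Substituting into (3.6) gives
$$
\operatorname{Var}f\le\frac{1+K}{2\sqrt\gamma}\,\omega\,\Pi.\qquad∎
$$

**Proof of Theorem 2 and of the second inequality in (2.4).** We may assume that $m=0$. We slice $f$ dyadically, as in [2]. The cut-off for each slice has to take all higher slices into account.

For $k\in\mathbb Z$ let $\tau_k(t)=\min\bigl((t-2^k)_+,2^k\bigr)$. These functions are non-decreasing, and their sum is $t_+$. Hence
$$
\sum_k\bigl(\tau_k(s)-\tau_k(t)\bigr)^2\le(s_+-t_+)^2. \tag{3.7}
$$
Put
$$
u_k=2^{-k}\tau_k(f),\qquad v_k=\operatorname{Var}u_k,\qquad V_k=\sum_{l\ge k}v_l,\qquad \Sigma=\sum_k2^kv_k.
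$$
We have $0\le u_k\le1$, and $u_k=0$ for large $k$, so these sums are finite. Moreover,
$$
\sum_k2^{k-1}V_k=\Sigma. \tag{3.8}
$$

Since $u_k$ vanishes with probability at least $1/2$,
$$
v_k\ge\tfrac12\,\mathbb Eu_k^2\ge\tfrac12\,\mathbb P(f\ge2^{k+1}).
$$
Also $\sum_k2^k\mathbf 1\{f\ge2^{k+1}\}\ge f_+/2$. Therefore
$$
\mathbb Ef_+\le4\Sigma. \tag{3.9}
$$

Let $h_k\in\mathcal F$ be the solution of $Lh_k=u_k-\mathbb Eu_k$ with mean zero, and define
$$
G_k=\Bigl(\sum_{l\ge k}|Dh_l|^2\Bigr)^{1/2},\qquad \varphi_k=(1-G_k/M)_+.
$$
Then $\|Lh_k\|^2=v_k$ and $\mathcal E(h_k)\le v_k/\gamma$. Hence $\|G_k\|^2\le V_k/\gamma$, and $\mathcal E(G_k)\le K^2V_k$ by (3.3).

Apply Proposition 2 to $\tau_k(f)$, $\tau_k(c_a)$, $h_k$ and $G_k$, with $\omega=2^k$. Since $v_k\le V_k$, we obtain
$$
2^kv_k\le\sum_a\mathbb E\bigl[(\tau_k(f)-\tau_k(c_a))\,\varphi_k\,D_ah_k\bigr]
+\frac{1+K}{M\sqrt\gamma}\,2^{k-1}V_k. \tag{3.10}
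$$

At each point $G_k$ is non-increasing in $k$, and $\varphi_k=0$ unless $G_k<M$. It follows that
$$
\sum_k\varphi_k^2\,|Dh_k|^2\le\sum_{k:\,G_k<M}|Dh_k|^2\le M^2. \tag{3.11}
$$

Now sum (3.10) over $k$. In the first term use the Cauchy–Schwarz inequality in the pair $(k,a)$, together with (3.7) and (3.11). In the second term use (3.8). This gives
$$
\Sigma\le M\,\Pi_++\frac{1+K}{M\sqrt\gamma}\,\Sigma,
\qquad\text{where}\quad
\Pi_\pm=\mathbb E\Bigl(\sum_a\bigl(f_\pm-(c_a)_\pm\bigr)^2\Bigr)^{1/2}.
$$
With $M=2(1+K)/\sqrt\gamma$ we get $\Sigma\le2M\Pi_+$. By (3.9),
$$
\mathbb Ef_+\le\frac{16(1+K)}{\sqrt\gamma}\,\Pi_+.
$$

The same bound holds for $f_-$ and $\Pi_-$. Finally, $(s_+-t_+)^2+(s_--t_-)^2\le(s-t)^2$ implies $\Pi_++\Pi_-\le\sqrt2\,\Pi$, and $16\sqrt2<23$. ∎

**Proof of Theorem 3.** (a) Take $h=(\lambda+L)^{-1}f$, and put $N=\langle f,Lh\rangle$. Then
$$
N=\lambda\,\mathcal E(h)+\|Lh\|^2\ge2\sqrt\lambda\,\sqrt{\mathcal E(h)}\,\|Lh\|. \tag{3.12}
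$$
By (3.6), $N\le(1+K)\,\omega\,\Pi/(4\sqrt\lambda)$. Since $1+K\le2/\sqrt\delta$, part (a) follows.

(b) We use two known inequalities.

- Cryan, Guo and Mousa [6] proved that, for strongly log-concave $\mu$, deleting a uniformly chosen element contracts relative entropy by the factor $1-1/r$. Equivalently, $\operatorname{Ent}F\le\sum_a\mathbb E\operatorname{Ent}\bigl(F\mid (X_{a'})_{a'\ne a}\bigr)$ for all non-negative $F\in\mathcal F$.
- By Diaconis and Saloff-Coste [8, Theorem A.1], a probability measure with smallest atom $p\le1/2$ satisfies $\operatorname{Ent}(g^2)\le\frac{\log(1/p-1)}{1-2p}\operatorname{Var}g$. The coefficient is read as $2$ when $p=1/2$, and it is always at most $2+\log(1/p)$.

Together they give
$$
\operatorname{Ent}(g^2)\le\beta\,\mathcal E(g)\quad\text{for } g\in\mathcal F,\qquad \beta=2+\log(1/b). \tag{3.13}
$$

Let $f=\mathbf 1_A$, $\alpha=\mu(A)$ and $g=\lambda(\lambda+L)^{-1}f$. Since $-L$ is a Markov generator, $g\ge0$ and $\mathbb Eg=\alpha$. The equality in (3.12) reads
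$$
N=\lambda^{-1}\mathcal E(g)+\|f-g\|^2.
$$

Suppose that $N\le\alpha/4$. Then $\|g\|^2\ge\alpha/4$ and $\mathcal E(g)\le\lambda\alpha/4$. By Jensen's inequality and (3.13),
$$
\frac\alpha4\log\frac1{4\alpha}\le\|g\|^2\log\frac{\|g\|^2}{(\mathbb Eg)^2}\le\operatorname{Ent}(g^2)\le\frac{\beta\lambda\alpha}4.
$$
Thus $N>\alpha/4$ whenever $\lambda<\lambda_0:=\beta^{-1}\log(1/(4\alpha))$. For such $\lambda$, part (a) with $\delta=1$ gives $\operatorname{Per}\mathbf 1_A\ge\alpha\sqrt\lambda/2$. Letting $\lambda\uparrow\lambda_0$ completes the proof. ∎

## 4. Proof of the Auxiliary Theorem

Both parts start from the identity
$$
\|Lh\|^2=\sum_{a,a'}\langle D_ah,D_{a'}h\rangle.
$$
We compare its terms with $\|D_{a'}D_ah\|^2$.

**Proposition 3.** *Let Assumption 2 hold, and put $\kappa=(1-\delta)/r$. For every symmetric $h$ and all $a,a'$,*
$$
\|D_{a'}D_ah\|^2\le(1-\kappa)\langle D_ah,D_{a'}h\rangle+\kappa\|D_ah\|^2. \tag{4.1}
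$$

*Proof.* For $a=a'$ the two sides are equal, because $D_a$ is an orthogonal projection.

Let $a\ne a'$. It is enough to prove (4.1) conditionally on the other $r-2$ coordinates. Let $R$ be the set that they form. In the rest of the proof, norms and scalar products refer to this conditional law.

The law of $(X_a,X_{a'})$ is proportional to the symmetric matrix $w_R$. Hence $P=P_R$ is self-adjoint with respect to the common marginal of the two coordinates. Since $h$ is symmetric, there is a single function $\eta$ such that
$$
E_{a'}h=\eta(X_a),\qquad E_ah=\eta(X_{a'}).
$$
It follows that $E_{a'}D_ah=(\eta-P\eta)(X_a)$. Therefore
$$
\begin{aligned}
\|D_ah\|^2&=\|h\|^2-\|\eta\|^2,\\
\langle D_ah,D_{a'}h\rangle&=\|h\|^2-2\|\eta\|^2+\langle\eta,P\eta\rangle,\\
\|D_{a'}D_ah\|^2&=\|h\|^2-\|\eta\|^2-\|\eta-P\eta\|^2.
\end{aligned}
$$
Subtracting the second line from each of the other two, we find
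$$
\begin{aligned}
\|D_{a'}D_ah\|^2-\langle D_ah,D_{a'}h\rangle&=\langle\eta,P(I-P)\eta\rangle,\\
\|D_ah\|^2-\langle D_ah,D_{a'}h\rangle&=\langle\eta,(I-P)\eta\rangle.
\end{aligned} \tag{4.2}
$$

By Assumption 2, every eigenvalue $t$ of $P$ satisfies $t=1$ or $t\le\kappa$. In both cases $t(1-t)\le\kappa(1-t)$. So the first quantity in (4.2) is at most $\kappa$ times the second, which is (4.1). ∎

**Proof of part (i).** Sum (4.1) over all $a$ and $a'$. The diagonal terms on the left add up to $\mathcal E(h)$, and $\kappa r=1-\delta$. Thus
$$
\mathcal E(h)\le\sum_{a,a'}\|D_{a'}D_ah\|^2\le\|Lh\|^2+(1-\delta)\,\mathcal E(h). \tag{4.3}
$$

Comparing the two ends of (4.3) gives $\delta\,\mathcal E(h)\le\|Lh\|^2$. So every non-zero eigenvalue of $L$ on $\mathcal F$ is at least $\delta$. By Assumption 1, the kernel of $L$ on $\mathcal F$ consists of the constants. This proves (3.1) with $\gamma=\delta$.

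Inserting $\mathcal E(h)\le\|Lh\|^2/\delta$ into the right side of (4.3) proves (3.2) with $K^2=1/\delta$. ∎

For part (ii) we use the duality of the Friedrichs angle [7]. If $P_H$ denotes the orthogonal projection onto a closed subspace $H$ of a Hilbert space, then
$$
\|P_HP_{H'}-P_{H\cap H'}\|=\|P_{H^\perp}P_{H'^\perp}-P_{H^\perp\cap H'^\perp}\|. \tag{4.4}
$$

**Proposition 4.** *In the setting of Theorem 4, for $a\ne a'$ and every $h$, there is a number $q_{aa'}\ge0$ such that*
$$
\langle D_ah,D_{a'}h\rangle\ge q_{aa'}-\theta_{aa'}\|D_ah\|\,\|D_{a'}h\|,
\qquad
\|D_{a'}D_ah\|^2\le q_{aa'}+\theta_{aa'}^2\|D_ah\|^2. \tag{4.5}
$$

*Proof.* Let $E_{aa'}$ be conditional expectation given all coordinates other than $a$ and $a'$. By the definition of maximal correlation,
$$
\|E_{a'}E_a-E_{aa'}\|\le\theta_{aa'}.
$$
Let $Z$ be the projection onto the intersection of the ranges of $E_a$ and $E_{a'}$. This intersection contains the range of $E_{aa'}$, so
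$$
E_{a'}E_a-Z=(E_{a'}E_a-E_{aa'})(I-Z).
$$
Hence this operator also has norm at most $\theta_{aa'}$.

Let $Q$ be the projection onto the intersection of the ranges of $D_a$ and $D_{a'}$, and put $W=D_{a'}D_a-Q$. By (4.4), $\|W\|\le\theta_{aa'}$. Moreover, $W=D_{a'}WD_a$ and $QW=0$. Consequently
$$
\langle D_ah,D_{a'}h\rangle=\|Qh\|^2+\langle WD_ah,D_{a'}h\rangle,
\qquad
\|D_{a'}D_ah\|^2=\|Qh\|^2+\|WD_ah\|^2.
$$
This gives (4.5) with $q_{aa'}=\|Qh\|^2$. ∎

**Proof of part (ii).** Summing the first inequality of (4.5) over $a\ne a'$, we obtain
$$
0\le\sum_{a\ne a'}q_{aa'}\le\|Lh\|^2-(1-\theta)\,\mathcal E(h). \tag{4.6}
$$
If $\theta<1$ and the Gibbs sampler is irreducible, this implies (3.1) with $\gamma=1-\theta$, as in part (i).

Each row of a matrix has Euclidean length at most the operator norm of the matrix, so $\sum_{a'}\theta_{aa'}^2\le\theta^2$. Sum the second inequality of (4.5), add the diagonal terms, and use (4.6):
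$$
\sum_{a,a'}\|D_{a'}D_ah\|^2\le\|Lh\|^2+(\theta+\theta^2)\,\mathcal E(h).
$$
Since (3.1) gives $\mathcal E(h)\le\|Lh\|^2/\gamma$, inequality (3.2) follows. ∎
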